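# CHERN ROOTS AND ABELIAN VARIETIES

Claude

*Autonomous unpublished manuscript*

This article proves a factorization theorem for Chern classes on complex tori and applies it to smooth subvarieties of small codimension in simple abelian varieties. Such a subvariety has the topology of the ambient variety in low degrees, as a complete intersection does ([So], [D1]). In projective space, Hartshorne conjectured that it is a complete intersection ([H2]). There the conjecture puts no condition on the cohomology class. On an abelian variety, which may carry many Hodge classes, its analogue puts a very strong one: the class should be a product of divisor classes.

Our main result (Corollary 5.2) is this cohomological form of the conjecture, with no hypothesis on the degree. Let $V$ be a smooth subvariety of codimension $c$ in a simple abelian variety $X$ of dimension large compared with $c$. There are classes $\omega_1,\dots,\omega_c$ in $\mathrm{NS}(X)\otimes\overline{\mathbf Q}$ such that
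$$[V]=\omega_1\cdots\omega_c\qquad\text{and}\qquad c(N_V)=(1+\omega_1)\cdots(1+\omega_c),$$
up to boundedly many products of classes of odd degree. This error term is *zero* in each of the following cases:

- the $\omega_j$ are distinct;
- $c\le2$;
- $\mathrm{End}(X)=\mathbf Z$;
- the Hodge group of $X$ is almost simple over $\mathbf Q$;
- the Hodge classes of $X$ are polynomials in divisor classes.

Behind this lies a statement about every vector bundle on every complex torus (Theorem 4.1). Up to an error of the same kind, bounded in terms of the rank alone, the Chern roots exist as actual divisor classes with algebraic coefficients.

In codimension $2$ we find the exact range: the conclusion holds for $\dim X\ge6$ and fails in dimension $5$ (§6). We also obtain that certain algebraic Weil classes are not rational combinations of classes of smooth subvarieties.

We do not prove that $V$ is a complete intersection, and our bounds are ineffective outside codimension $2$. The last section states a conjecture on the rationality of the $\omega_j$.

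## 1. Preliminaries and notation

We work over $\mathbf C$. Subvarieties are irreducible, vector bundles are holomorphic, and Chern classes are taken in rational cohomology. We write $e_k$ for the $k$-th elementary symmetric function.

(1.1) Let $X$ be a complex torus. Put $A=H^{1,0}(X)$ and $B=H^{0,1}(X)$, so that $H^\bullet(X,\mathbf C)=\bigwedge(A\oplus B)$. An endomorphism $g$ of $A$ extends to an algebra endomorphism that is the identity on $B$; we still call it $g$.

The group $\mathrm{Aut}(\mathbf C)$ acts on $H^\bullet(X,\mathbf Q)\otimes\mathbf C$, and a stable subspace is defined over $\mathbf Q$. In particular, a finite stable subset of $H^{1,1}(X)$ lies in $\mathrm{NS}(X)\otimes\overline{\mathbf Q}$.

(1.2) If $X$ is a simple abelian variety, the Hodge structure $H^1(X,\mathbf Q)$ is irreducible. Hence every nonzero element of $\mathrm{NS}(X)\otimes\mathbf Q$ is a nondegenerate $2$-form. Every smooth subvariety of $X$ has ample normal bundle ([H1]).

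(1.3) A class is *$b$-negligible* if it is a sum of at most $b$ products of two complex classes of odd degree. Its $(b+1)$-st power is then zero.

(1.4) Let $\Lambda$ be a commutative $\mathbf Q$-algebra and $\mathcal C$ a commutative $\Lambda$-algebra. A linear form $\tau:\mathcal C\to\Lambda$ is a *trace of rank $r$* if $\tau(1)=r$ and
$$\sum_{\sigma\in\mathfrak S_{r+1}}\operatorname{sgn}(\sigma)\prod_{(i_1\dots i_l)}\tau(x_{i_1}\cdots x_{i_l})=0\tag{$*$}$$
for all $x_1,\dots,x_{r+1}$, the product being over the cycles of $\sigma$. The notion goes back to Frobenius (see [BR]). The trace of $r\times r$ matrices over a commutative ring satisfies $(*)$, whether or not the matrices commute ([P]).

The *characteristic polynomial* $P_x$ of $x\in\mathcal C$ is the monic polynomial of degree $r$ with Newton sums $\tau(x),\dots,\tau(x^r)$. We use three facts.

(a) Taking $x_1=\dots=x_r=x$ in $(*)$ gives $\tau(P_x(x)\,\mathcal C)=0$.

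(b) If $\varepsilon$ is idempotent, $(*)$ gives $(\tau(\varepsilon)-1)\cdots(\tau(\varepsilon)-r)\,\tau(\varepsilon x)=0$. So $\tau(\varepsilon\,\mathcal C)=0$ when $\tau(\varepsilon)$ is nilpotent.

(c) If $\Lambda$ is an algebraically closed field and $\mathcal C=\Lambda[y,z]$, then $\tau$ is the sum of the evaluations at $r$ points of $\Lambda^2$, unique up to order ([BR] and the Lefschetz principle).

(1.5) Let $G$ be a vector bundle on a complex manifold $V$. The curvature $\Theta=D'\bar\partial+\bar\partial D'$ of a Chern connection represents the Atiyah class $a(G)\in H^1(V,\mathcal End\,G\otimes\Omega_V)$. For a $\bar\partial$-closed $G$-valued $(0,q)$-form $\beta$ we have $\Theta\wedge\beta=\bar\partial D'\beta$. Thus *$a(G)$ annihilates $H^\bullet(V,G)$.*

Write the curvature of a bundle $F$ locally as $\sum a_i\otimes dz_i$, where the $a_i$ are matrices of $(0,1)$-forms. Taking $G=\mathcal End\,F\otimes\Omega_V$ and $\beta=a(F)$ gives the Bianchi identity of [K]: the class of
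$$\sum(a_ia_j+a_ja_i)\otimes dz_i\otimes dz_j$$
is, up to sign, the class obtained by letting $a(\Omega_V)$ act on the factor $\Omega_V$ of $a(F)$.

## 2. Smooth subvarieties

The topological input is the following consequence of Sommese's homotopy theorem ([So]; see [D1], §2).

**Theorem 2.1** (Sommese). *Let $V$ be a smooth subvariety of codimension $c$ in a simple abelian variety $X$ of dimension $n$. The restriction $H^q(X,\mathbf Z)\to H^q(V,\mathbf Z)$ is bijective for $q\le n-2c$.*

Debarre studied Hartshorne's problem for $c=2$ on a general principally polarized abelian variety $(X,\theta)$, and treated the classes $e\theta^2$ with $e\le8$ when $n\ge11$ ([D2]). He also found restrictions on $[V]$, later extended by Benoist and Debarre ([BD]). These are congruences, and say nothing about sufficiently divisible classes. With rational coefficients there is no topological obstruction at all ([BV]). We shall therefore use cohomology groups that have no topological counterpart.

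**Proposition 2.2.** *Let $m\ge1$. Assume either that $V=X$ is a complex torus, or that $V\subset X$ is as in Theorem 2.1 with $n>(c+1)(m+1)$. For $k\le m$, the restrictions*
$$H^{2k}(X,\mathbf Q)\to H^{2k}(V,\mathbf Q)\qquad\text{and}\qquad H^k(X,\Omega_X^{\otimes k})\to H^k(V,\Omega_V^{\otimes k})$$
*are bijective.*

**Proof.** We may assume $c>0$. Theorem 2.1 gives the first assertion and, with the Hodge decomposition, $H^k(X,\mathcal O_X)\simeq H^k(V,\mathcal O_V)$.

The $k$-th tensor power of the complex $N_V^\vee\to A\otimes\mathcal O_V$ resolves $\Omega_V^{\otimes k}$. Its term of degree $-j$ is a sum of copies of $(N_V^\vee)^{\otimes j}$. So it suffices to show that $H^i(V,(N_V^\vee)^{\otimes j})=0$ for $1\le j\le k$ and $i\le k+j$.

For an ample bundle $E$ of rank $e$, Le Potier's theorem gives $H^q(V,K_V\otimes\bigwedge^jE)=0$ for $q>e-j$ ([L], Theorem 7.3.5). Apply it to $E=N_V^{\oplus j}$, whose $j$-th exterior power has $N_V^{\otimes j}$ as a direct summand. By duality, our group vanishes when $n-c-i>jc-j$, which follows from the hypothesis on $n$. ∎

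In this range we regard the Chern classes of a bundle on $V$ as Hodge classes on $X$.

**Proposition 2.3.** *Keep these hypotheses. Let $F$ be a bundle of rank $r$ on $V$, and put $p_k=k!\,\mathrm{ch}_k(F)$. For $g\in\mathrm{End}(A)$, define a linear map*
$$\tau_g:\mathbf C[y,z]\longrightarrow H^{\rm even}(X,\mathbf C)/H^{>2m}$$
*by $\tau_g\bigl((sy+tz)^k\bigr)=(s+tg)\,p_k$ for all $s,t\in\mathbf C$. Then $\tau_g$ satisfies $(*)$.*

**Proof.** Normalize the curvature $\Theta$ of $F$ so that $\operatorname{tr}\Theta^k$ represents $p_k$. For $k\le m$, let $t_k\in H^k(V,\Omega_V^{\otimes k})$ be the class of
$$\sum\operatorname{tr}(a_{i_1}\cdots a_{i_k})\otimes dz_{i_1}\otimes\dots\otimes dz_{i_k}.$$

We claim that $t_k$ is alternating. The cyclic permutation acts on it by its sign, because the $a_i$ have degree $1$. By (1.5), the sum of $t_k$ and its image under the transposition $(1\,2)$ is, up to sign, obtained by letting $a(\Omega_V)$ act on the first factor of $t_{k-1}$. By Proposition 2.2, $t_{k-1}$ is a sum of classes $w\otimes\alpha_1\otimes\dots\otimes\alpha_{k-1}$, with $w\in H^{k-1}(V,\mathcal O_V)$ and the $\alpha_j$ holomorphic $1$-forms. Since $a(\Omega_V)$ annihilates $\alpha_1$, the claim follows.

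Now consider the commutative algebra
$$\mathcal C(V)=\bigoplus_kH^k\Bigl(V,\bigwedge\nolimits^k(\Omega_V\oplus\Omega_V)\Bigr).$$
Let $\Theta'$ and $\Theta''$ be the images of $\Theta$ under the two inclusions of $\Omega_V$ in $\Omega_V\oplus\Omega_V$. Locally they are $r\times r$ matrices over a commutative ring of even forms, so traces of words in $\Theta'$ and $\Theta''$ satisfy $(*)$. The class of the trace of a word of length $k\le m$ is an image of $t_k$. By the claim, it does not depend on the order of the letters. Hence $y^iz^j\mapsto[\operatorname{tr}\Theta'^i\Theta''^j]$ satisfies $(*)$ in degrees at most $m$.

By Proposition 2.2, $\mathcal C(X)\to\mathcal C(V)$ is bijective in these degrees. Composing its inverse with the algebra morphism $\mathcal C(X)\to H^\bullet(X,\mathbf C)$ induced by $(1,g):A\oplus A\to A$, we obtain $\tau_g$. ∎

## 3. Tori of unbounded dimension

One may think of the Atiyah class as a Higgs field, and of the Chern roots as its eigenvalues. To speak of eigenvalues we need a ring that is close to a domain. We obtain one by the method that Erman, Sam and Snowden introduced for polynomial rings ([ESS]).

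Fix a sequence of complex tori $X_i$ and a nonprincipal ultrafilter on $\mathbf N$, to which "almost all" refers. Let $\mathbf k$ be the ultrapower of $\mathbf C$, an algebraically closed field. Let $R_m$ be the ultraproduct of the spaces $H^m(X_i,\mathbf C)$.

The sum $R=\bigoplus R_m$ is a graded-commutative $\mathbf k$-algebra, bigraded by Hodge type. The group $\Gamma=\prod\mathrm{GL}(A_i)$ acts on it by bigraded algebra automorphisms. The group $\Sigma=\prod\mathrm{Aut}(\mathbf C)$ acts by ring automorphisms that preserve total degree.

The next statement is the graded-commutative version of the polynomiality theorem of [ESS].

**Proposition 3.1.** *Homogeneous elements lifting a basis of $R_+/R_+^2$ generate $R$ freely as a graded-commutative algebra.*

**Proof.** Let $\tilde R$ be the free algebra on these elements; it surjects onto $R$. Suppose that $\Phi\ne0$ is a homogeneous element of the kernel, of minimal degree $m$. It has no linear term. Let $x$ be a generator of maximal degree $d$ among those that occur in $\Phi$. Then $d<m$.

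Contraction with a sequence of vectors is a derivation $\partial$ of $R$ of degree $-1$, and no nonzero element of positive degree is killed by all these derivations. Lift $\partial$ to a derivation $\tilde\partial$ of $\tilde R$. By minimality, $\tilde\partial\Phi=0$.

The graded commutator of $\tilde\partial$ and $\partial/\partial x$ has degree $-d-1$, so it kills $\Phi$. Hence $\tilde\partial(\partial\Phi/\partial x)=0$ for every $\partial$. Thus $\partial\Phi/\partial x$ is a nonzero element of the kernel of degree $m-d$, a contradiction. ∎

Let $\mathfrak a$ be the ideal generated by the elements of odd degree. It is a nil ideal. An element of even degree lies in $\mathfrak a$ exactly when, for some $b$, almost all its components are $b$-negligible.

The quotient $S=R/\mathfrak a$ is a bigraded polynomial ring on which $\Gamma$ and $\Sigma$ act. After choosing bihomogeneous generators, we may also view $S$ as a subring of $R^{\rm even}$, and $R^{\rm even}$ is then a free $S$-module.

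**Lemma 3.2.** *Let $\pi\in S$ be nonzero of bidegree $(p,q)$, with $p>0$. The line $\mathbf k\pi$ has an infinite $\Gamma$-orbit.*

**Proof.** Every element of $\Gamma$ has roots of all orders, so $\Gamma$ acts trivially on any finite orbit. Suppose then that the line is stable.

Write $A_i$ as the sum of $p+1$ subspaces of equal dimension and a remainder of dimension at most $p$. This refines the gradings of $R$ and $S$. Components that involve the remainder lie in the ideal generated by $R_1$, and so vanish in $S$.

Rescaling the $p+1$ subspaces shows that $\pi$ is homogeneous in each of them. Permuting them shows that these $p+1$ degrees are equal. Their sum is $p$, which is absurd. ∎

## 4. The factorization theorem

**Theorem 4.1.** *Given $r\ge1$ and $c\ge0$, there is an integer $b$ with the following property. Let $X$ be a complex torus, $V\subset X$ a smooth subvariety of codimension $c$, and $F$ a bundle of rank $r$ on $V$. If $c>0$, assume that $X$ is a simple abelian variety of dimension at least $b$. Then there are classes $\omega_1,\dots,\omega_r\in\mathrm{NS}(X)\otimes\overline{\mathbf Q}$, permuted by $\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$, such that the Hodge classes*
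$$\nu_k=c_k(F)-e_k(\omega_1,\dots,\omega_r),\qquad 1\le k\le r,$$
*are $b$-negligible. They are all zero if the $\omega_j$ are pairwise distinct.*

**Remarks 4.2.** 1) For $c=0$, the torus is arbitrary. The error term leaves room for bundles pulled back from a quotient of small dimension.

2) When $X$ is simple of large dimension $n$, the $\omega_j$ are unique up to order. Indeed, unique factorization in $S[\lambda]$ shows that two such families differ by $2$-forms of bounded rank. But by (1.2), a nonzero element of $\mathrm{NS}(X)\otimes\overline{\mathbf Q}$ with at most $r^2$ conjugates has rank at least $2n/r^2$.

**Proof of the theorem.** Suppose that, for every large $i$, we have a counterexample $(X_i,V_i,F_i)$ with $b=i$, and form the ring $R$. Proposition 2.3 applies, for each $m$, to almost all $i$. So for every $g\in\Gamma$ we obtain, by linearity, a trace of rank $r$
$$\tau_g:R^{\rm even}[y,z]\longrightarrow R^{\rm even}.$$

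The characteristic polynomial of $y$ is
$$P(\lambda)=\lambda^r-c_1\lambda^{r-1}+\dots+(-1)^rc_r,$$
where $c_k\in R_{k,k}$ is the sequence of the classes $c_k(F_i)$. That of $z$ is $gP$, and that of $y+tz$ is $(1+tg)P$ for $t\in\mathbf k$. The group $\Sigma$ fixes $P$. A bar will denote reduction modulo $\mathfrak a$.

The first step uses purity of the branch locus, as does the proof of the connectedness theorem in [D1], §4.

**Lemma 4.3.** *The polynomial $\bar P$ is a product of linear factors in $S[\lambda]$.*

**Proof.** Let $K$ be the fraction field of $S$, and fix $g\in\Gamma$. By (1.4c), $\bar\tau_g$ is the sum of the evaluations at $r$ points $(\alpha_j,\beta_j)\in\overline K^2$. By uniqueness, these points are permuted by $\mathrm{Gal}(\overline K/K)$.

Choose $t\in\mathbf k$ such that $1+tg$ is invertible and $\alpha+t\beta$ takes distinct values at distinct points. The polynomials $\bar P$, $g\bar P$ and $(1+tg)\bar P$ have roots $\alpha_j$, $\beta_j$ and $\alpha_j+t\beta_j$ respectively. They are transforms of one another by automorphisms of $K$. So they have the same number of distinct roots, which gives
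$$\alpha_j=\alpha_l\iff\beta_j=\beta_l.\tag{4.4}$$

Their splitting fields also have the same degree. The third contains the first two, so all three coincide. Thus the splitting field $K'$ of $g\bar P$ is independent of $g$.

It follows that $\Gamma$ permutes the prime elements of $S$, taken up to scalars, that ramify in $K'$. These divide the discriminant of the squarefree part of $\bar P$, so they are bihomogeneous and finite in number. By Lemma 3.2, their bidegrees have the form $(0,q)$. Complex conjugation fixes $\bar P$, so it also permutes them, and it exchanges the two degrees. Hence there are no such primes.

The coefficients of $\bar P$ involve finitely many of the variables of $S$. The splitting field over these variables defines a cover of an affine space over $\mathbf k$ that is unramified in codimension $1$. By purity it is étale, hence trivial. So the roots of $\bar P$ lie in $K$, and therefore in $S$. ∎

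Write $\bar P=\prod_{j=1}^s(\lambda-\xi_j)^{r_j}$, with distinct $\xi_j\in S$. They have bidegree $(1,1)$.

**Lemma 4.5.** *There is a unique factorization $P=P_1\cdots P_s$ into monic polynomials of $R^{\rm even}[\lambda]$ with $\bar P_j=(\lambda-\xi_j)^{r_j}$.*

**Proof.** Put $\delta=\prod_{j<l}(\xi_j-\xi_l)\in S$. Since $\mathfrak a$ is a nil ideal, Hensel's lemma gives a unique such factorization over $R^{\rm even}[1/\delta]$. This ring contains $R^{\rm even}$, so only the absence of denominators is in question.

Let $\varepsilon_j(y)$ be the idempotents of $R^{\rm even}[1/\delta][y]/(P(y))$ that correspond to the $P_j$. By (1.4a) and Newton's formulas, $\tau_g$ induces the usual trace on this algebra. The Newton sums of $P_j$ are therefore the elements $\tau_g(\varepsilon_j(y)y^k)$.

The factors $\xi_j-\xi_l$ of $\delta$ are irreducible, and the lines they span have stabilizers of infinite index by Lemma 3.2. A group is not a finite union of cosets of subgroups of infinite index ([N]). So we can choose $g$ such that $\delta'=g\delta\in S$ is prime to $\delta$.

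Over $R^{\rm even}[1/\delta']$, the polynomial $gP$ gives idempotents $\varepsilon'_j(z)$ in the same way. By (4.4), we can number them so that $\bar\tau_g(\varepsilon_j\varepsilon'_l)=0$ for $j\ne l$.

Now work over $R^{\rm even}[1/\delta\delta']$. By (1.4a), $\tau_g$ factors through the quotient by $P(y)$ and $(gP)(z)$. For $j\ne l$, the idempotent $\varepsilon_j\varepsilon'_l$ of this quotient has nilpotent trace, so $\tau_g$ kills its multiples by (1.4b). Consequently
$$\tau_g(\varepsilon_j\,y^k)=\tau_g(\varepsilon_j\varepsilon_j'\,y^k)=\tau_g(\varepsilon'_j\,y^k).$$
This element lies in $R^{\rm even}[1/\delta]\cap R^{\rm even}[1/\delta']$. The intersection is $R^{\rm even}$, because that ring is free over the factorial ring $S$. ∎

We finish the proof of the theorem. By uniqueness, the $P_j$ are bihomogeneous when $\lambda$ has bidegree $(1,1)$, and they are permuted by $\Sigma$. Define $\eta_j\in R_{1,1}$ by
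$$P_j=\lambda^{r_j}-r_j\eta_j\lambda^{r_j-1}+\cdots.$$
Let $\omega_1,\dots,\omega_r$ be the $\eta_j$, each repeated $r_j$ times. Then $P\equiv\prod(\lambda-\omega_j)$ modulo $\mathfrak a$, with equality if all the $r_j$ are $1$.

For almost all $i$, the $i$-th components of the $\omega_j$ are permuted by $\mathrm{Aut}(\mathbf C)$. Otherwise a sequence of offending automorphisms would give an element of $\Sigma$ that does not permute the $\omega_j$. By (1.1), these components lie in $\mathrm{NS}(X_i)\otimes\overline{\mathbf Q}$.

The conclusion of the theorem thus holds for almost all $i$, with a value of $b$ independent of $i$. This contradicts the choice of the sequence. ∎

## 5. Simple abelian varieties

On a simple abelian variety, Hodge theory often removes the error term.

**Theorem 5.1.** *In Theorem 4.1, assume that $X$ is a simple abelian variety whose dimension is large enough in terms of $r$ and $c$. Then $\nu_k=0$ in each of the following cases:*

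(i) *$k\le2$;*

(ii) *$\mathrm{End}(X)=\mathbf Z$;*

(iii) *the Hodge group of $X$ is almost simple over $\mathbf Q$;*

(iv) *$c_k(F)$ is a polynomial in divisor classes.*

Take $F=N_V$. The self-intersection formula identifies $c_c(N_V)$ with $[V]$, and we obtain the result announced in the introduction.

**Corollary 5.2.** *For every $c$ there are integers $n_0$ and $b$ with the following property. Let $V$ be a smooth subvariety of codimension $c$ in a simple abelian variety $X$ of dimension at least $n_0$. There are classes $\omega_1,\dots,\omega_c\in\mathrm{NS}(X)\otimes\overline{\mathbf Q}$, permuted by the Galois group, such that*
$$[V]=\omega_1\cdots\omega_c\qquad\text{and}\qquad c_k(N_V)=e_k(\omega_1,\dots,\omega_c)$$
*up to $b$-negligible classes. The equalities are exact if the $\omega_j$ are distinct, if $c\le2$, if* (ii) *or* (iii) *holds, or if the Hodge classes of $X$ of degree at most $2c$ are polynomials in divisor classes.*

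**Remarks 5.3.** 1) When the equalities are exact, the Chern numbers of $V$ are given by the formulas for a complete intersection. In all cases, if $[V]$ is a polynomial in divisor classes, it is a single product.

This is a severe restriction. Suppose that $\mathrm{End}(X)\otimes\mathbf Q$ is a totally real field of degree $n=\dim X$. Products of $c$ divisor classes then span a space of dimension $\binom nc$, but depend on at most $cn$ parameters.

2) Let $c\ge2$. Let $X$ be the Prym variety of an étale cyclic cover, of prime degree $p\ge5$, of a very general curve of genus $c+1$. Then $H^1(X,\mathbf Q)$ has dimension $2c$ over $\mathbf Q(\zeta_p)$. Its top exterior power over that field consists of Weil classes of codimension $c$, which are algebraic by Schoen ([Sc]).

The monodromy computation of [Lo] shows that the Hodge group is the special unitary group. So $X$ is simple, (iii) holds, and the nonzero Weil classes are not polynomials in divisor classes. For $p$ large, they are therefore not rational combinations of classes of smooth subvarieties. When $c=2$, any $p\ge5$ will do, by §6. This gives a negative answer to the question considered in [Kl] and [BV].

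3) We do not know whether $\nu_k=0$ on every simple abelian variety of large dimension.

**Proof of the theorem.** We show that, for fixed $k$ and $b$, a $b$-negligible Hodge class $\nu$ of degree $2k$ vanishes when $X$ is simple of large dimension. Here we assume (i), (ii), (iii), or that $\nu$ is a polynomial in divisor classes, which covers (iv).

Suppose not. Take counterexamples $(X_i,\nu_i)$, all in the same case, with $n_i=\dim X_i\to\infty$. In the first three cases, let $G_i$ be the Hodge group. In the last, let it be the identity component of the centralizer of $\mathrm{End}(X_i)$ in the symplectic group of a polarization. This connected reductive $\mathbf Q$-group fixes $\nu_i$ and contains the Hodge group, hence $-1$.

The $\nu_i$ define a nonzero element $\nu\in\mathfrak a$. By Proposition 3.1, the graded ring of $R$ for the $R_+$-adic filtration is free on $R_+/R_+^2$. There is a smallest graded subspace of $R_+/R_+^2$ in whose elements the initial form of $\nu$ can be written, and it is finite-dimensional.

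Each monomial of $\nu$ has at least two odd factors. So this subspace has a nonzero component $Z$ of some odd degree $q\le k$. Being canonical, $Z$ is stable under $\prod G_i(\mathbf C)$ and under $\Sigma$. Lift a basis of $Z$ to $R_q$. For almost all $i$, the components of these lifts span a subspace $Z_i\subset H^q(X_i,\mathbf C)$ of dimension $s=\dim Z$.

The *strength* of a class is the least number of products of two classes of positive degree that add up to it. There is an integer $m$ such that, for almost all $i$:

(a) the image of an element of $Z_i$ under $G_i(\mathbf C)$ or $\mathrm{Aut}(\mathbf C)$ differs from an element of $Z_i$ by a class of strength at most $m$;

(b) every nonzero element of $Z_i$ has strength greater than $(2q+2)m$.

Indeed, if no $m$ satisfied (a), a sequence of worse and worse violations would contradict the stability of $Z$. Assertion (b) holds because the lift of $Z$ meets $R_+^2$ only in $0$. Fix such an $i$ with $n_i$ large, and drop the index from $X$, $G$ and $n$.

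If $q=1$, a class of finite strength is zero. So $Z_i$ is a rational Hodge substructure of $H^1(X,\mathbf C)$ of dimension $s<2n$, contrary to (1.2). This settles case (i).

In general, for $h\in G(\mathbf C)$ and $x\in Z_i$, let $\rho(h)x$ be the element of $Z_i$ that differs from $hx$ by a class of strength at most $m$. By (b), it is unique, and $\rho$ is a linear representation. It is algebraic because its graph is constructible. We have $\rho(-1)=-1$, since $q$ is odd.

The same recipe attaches to $\sigma\in\mathrm{Aut}(\mathbf C)$ a semilinear bijection of $Z_i$ that conjugates $\rho(h)$ to $\rho(\sigma h)$. So $\ker\rho$ is defined over $\mathbf Q$.

Let $\mu$ be the index of the division algebra $\mathrm{End}(X)\otimes\mathbf Q$. It satisfies $\mu^2\le2n$.

*Cases* (ii) *and* (iii). The group $G$ is semisimple. Each irreducible constituent of $H^1(X,\mathbf C)$ has multiplicity $\mu$, and is a tensor product of trivial or minuscule representations of the simple factors of $G_{\mathbf C}$ ([Se], §3).

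We claim that $\ker\rho$ is finite. In case (iii), it is a proper normal $\mathbf Q$-subgroup. In case (ii), $H^1(X,\mathbf C)$ is irreducible and self-dual. A minuscule weight is not in the root lattice, so the centre of each simple factor acts by a nontrivial scalar, necessarily $-1$. Thus $\rho$ is nontrivial on every simple factor.

Hence $\dim G\le s^2$. The sum of the dimensions of the distinct constituents is then bounded in terms of $s$. But this sum is $2n/\mu\ge\sqrt{2n}$, a contradiction.

*Last case.* By [M], §2, $G_{\mathbf C}$ is a product of groups $\mathrm{Sp}_{2l}$, $\mathrm{SO}_{2l}$ or $\mathrm{GL}_l$, permuted transitively by the Galois group. The weights of $H^1(X,\mathbf C)$ are the standard characters $\pm\chi_1,\dots,\pm\chi_L$, each with multiplicity $\mu$. Thus $L=n/\mu\ge\sqrt{n/2}$.

The representation $\rho$ is nontrivial and its kernel is rational, so it is nontrivial on each factor. By Weyl symmetry, every $\chi_j$ occurs in the expression of some weight of $\rho$.

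Let $\chi=\sum m_j\chi_j$ be a weight of $\rho$. Let $h$ be the element of the maximal torus with $\chi_j(h)=2^{\operatorname{sgn}(m_j)}$. The polynomial $f(T)=\prod_{a=-q}^q(T-2^a)$ satisfies $f(h)=0$ on $H^q(X,\mathbf C)$. For $x\in Z_i$, the class $f(\rho(h))x$ therefore has strength at most $(2q+1)m$, and is zero by (b).

So $\chi(h)=2^{\sum|m_j|}$ is a root of $f$, and $\sum|m_j|\le q$. As $\rho$ has at most $s$ weights, we get $L\le sq$, again a contradiction. ∎

## 6. Codimension two

In rank $2$, linear algebra replaces the passage to the limit and gives explicit bounds.

**Theorem 6.1.** *Let $X$ be a simple abelian variety of dimension $n$.*

(i) *If $n\ge5$, every bundle $E$ of rank $2$ on $X$ satisfies $c_1(E)^2-4c_2(E)=dM^2$ for some $d\in\mathbf Q$ and $M\in\mathrm{NS}(X)$.*

(ii) *If $n\ge6$, every smooth subvariety $V$ of codimension $2$ satisfies $[V]=\omega_1\omega_2$ and $c(N_V)=(1+\omega_1)(1+\omega_2)$, with $\omega_1,\omega_2\in\mathrm{NS}(X)\otimes\mathbf Q(\sqrt d)$ for some $d\in\mathbf Q$.*

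**Remark 6.2.** The bound in (ii) is optimal. Let $n=5$, and let $\mathrm{End}(X)\otimes\mathbf Q$ be a totally real quintic field. Four general sections of a sum of five very ample line bundles $L_j$ degenerate along a smooth threefold of class $e_2(L_1,\dots,L_5)$ ([Kl]).

The quadratic form $e_2$ is nondegenerate, so these classes are Zariski dense in the $10$-dimensional span of the products of two divisor classes. The products themselves form a set of dimension at most $9$.

**Proof of the theorem.** Let $T=T_0X$. For $u\in T$, let $a_u\in H^1(X,\mathcal End\,E)$ be the trace-free part of the contraction of $a(E)$ with $u$. Since $\Omega_X$ is trivial, (1.5) gives $a_ua_v+a_va_u=0$. Trace-free $2\times2$ matrices of $1$-forms satisfy $a_ua_v-a_va_u=\operatorname{tr}(a_ua_v)\,\mathrm{Id}$.

Put $D(u,v)=\operatorname{tr}(a_ua_v)\in\bigwedge^2B$. Then $2a_ua_v=D(u,v)\,\mathrm{Id}$, and $a_u^2=0$ gives
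$$D(u,v)\wedge D(u,v')=0\qquad\text{for all }u,v,v'\in T.\tag{6.3}$$

Up to a nonzero constant, $D$ is the class $\Delta=c_1(E)^2-4c_2(E)$. We may assume $\Delta\ne0$. The smallest subspace $H$ of $H^1(X,\mathbf C)$ with $\Delta\in\bigwedge^4H$ is a rational Hodge substructure. So is the space of linear forms dividing $\Delta$, which has dimension at most $4$. By (1.2), it follows that:

(a) $D$ does not take its values in $\bigwedge^2B'$ for any proper subspace $B'\subset B$;

(b) the values of $D$ have no common linear factor.

By (6.3), $L_u=D(u,T)$ is a linear space of decomposable bivectors. Such a space is either contained in $w\wedge B$ for some $w$, or equal to $\bigwedge^2B_u$ with $\dim B_u=3$. For general $u$ and $v$, the bivector $D(u,v)$ is a nonzero element of $L_u\cap L_v$. If the general $L_u$ were a line, it would be constant, contrary to (a).

Suppose that $L_u=\bigwedge^2B_u$ for general $u$. By (a), general $u$ and $u'$ have $B_u\ne B_{u'}$, and these spaces meet in a plane. For general $v$, the plane of $D(u,v)$ is a general plane of $B_u$, so it differs from the plane of $D(u',v)$. These two planes span $B_v$. Hence $B_v$ lies in the $4$-dimensional space $B_u+B_{u'}$, contrary to (a).

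So for general $u$, there is a unique line $\mathbf Cw_u$ with $L_u\subset w_u\wedge B$. It is not constant, by (b). Hence $D(u,v)$ is a nonzero multiple of $w_u\wedge w_v$ for general $u,v$, and the $w_u$ span $B$ by (a).

For a general basis $(u_i)$ of $T$, the corresponding $w_i$ thus form a basis of $B$, and
$$D(u_i,u_j)=\lambda_{ij}\,w_i\wedge w_j,\qquad\lambda_{ij}=\lambda_{ji}\ne0\quad(i\ne j).$$
Polarizing (6.3) gives $\lambda_{ij}\lambda_{kl}=\lambda_{kj}\lambda_{il}$ for distinct indices. Therefore $\lambda_{ij}=\mu_i\mu_j$ for suitable $\mu_i$, and $\Delta=\omega^2$ for a nondegenerate form $\omega\in H^{1,1}(X)$.

For $\sigma\in\mathrm{Aut}(\mathbf C)$, we have $(\omega-\sigma\omega)(\omega+\sigma\omega)=0$. One of the two factors has rank at least $n$, hence at least $6$, and multiplication by such a form is injective on $2$-forms. So $\sigma\omega=\pm\omega$. The line $\mathbf C\omega$ is therefore rational, which proves (i).

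For (ii), Theorem 2.1 gives a line bundle $L$ on $X$ that restricts to $\det N_V$ ([D1], Corollary 2.2). It is ample on $V$, hence nondegenerate by (1.2).

If $H^2(X,L^{-1})$ were nonzero, $c_1(L)$ would have exactly two positive eigenvalues. Choose a constant Kähler form $\kappa$ for which its eigenvalues are $\frac12,\frac12,-1,\dots,-1$. Its trace on every subspace of dimension $n-2$ is then negative, which contradicts $L\cdot\kappa^{n-3}\cdot V>0$.

So $H^2(X,L^{-1})=0$. Serre's construction then exhibits $V$ as the zero locus of a section of a bundle $E$ of rank $2$. Apply (i), and take $\omega_{1,2}=\frac12\bigl(c_1(E)\pm\sqrt d\,M\bigr)$. ∎

## 7. Conjecture

If a bundle becomes an iterated extension of line bundles after an isogeny, its Chern roots are rational. This suggests the following strengthening of Theorem 5.1.

**Conjecture 7.1.** *Let $E$ be a bundle of rank $r$ on a simple abelian variety $X$ whose dimension is large compared with $r$. Then $c(E)=\prod(1+\omega_j)$ with $\omega_j\in\mathrm{NS}(X)\otimes\mathbf Q$.*

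For $r=2$, it asks that the number $d$ of Theorem 6.1 be a square. This already contains a large part of Hartshorne's conjecture. A stable bundle of rank $2$ on $\mathbf P^n$ has $c_1^2-4c_2<0$, so its pullback by a finite morphism $X\to\mathbf P^n$ would have $d<0$. The conjecture would thus exclude such bundles for large $n$.

The identities of Proposition 2.3 cannot prove it on their own, since they hold for the power sums of arbitrary complex classes of type $(1,1)$.
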